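\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\DeclareMathOperator{\MY}{MY}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\DHm}{DH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\env}{env}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\sm}{\mathsf m}
\newcommand{\pp}{\mathsf p}
\newcommand{\ee}{\mathbf e}
\newcommand{\bL}{\mathbf L}
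\newcommand{\sV}{\mathscr V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\mP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title[Miyaoka--Yau inequality for polarized klt varieties]{The Miyaoka--Yau inequality and optimal destabilization for polarized klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective klt variety of dimension $n\ge2$ with an arbitrary ample polarization $L$. We prove that
\[
\bigl(2(n+1)\widehat c_2(X)-nc_1(X)^2\bigr)\cdot L^{n-2}\ge-\frac{\sC^2+n^2\sP}{n+2}\,L^n,
\]
where $\sC$ is Donaldson's $L^2$-measure of the K-instability of $(X,L)$ and $\sP$ is the squared Hodge norm of the primitive part of $c_1(X)$. Equality holds precisely for the finite quasi-\'etale quotients of abelian varieties and of certain explicit weighted projective bundles over ball quotients. For $L=-K_X$ this strengthens the inequality of Hisamoto and Iwai involving the delta invariant.
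\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a projective klt variety $X$ of dimension $n\ge2$ and an ample $\Q$-Cartier divisor $L$, put
\[
\MY(X,L)\coloneqq\bigl(2(n+1)\widehat c_2(X)-nc_1(X)^2\bigr)\cdot L^{n-2}.
\]
The theorem of Miyaoka \cite{Miy77} and Yau \cite{Yau77} says that $\MY(X,K_X)\ge0$ if $X$ is smooth and $K_X$ is ample. For klt varieties, nonnegativity and uniformization in the equality case are known when $L=K_X$ \cite{GKPT19,GKPT20}, when $K_X\equiv0$ \cite{LT18}, and when $L=-K_X$ and $X$ is K-semistable \cite{GKP22,DGP24}. See \cite{IJZ25} for the case where $\pm K_X$ is big.

The number $\MY(X,L)$ can be negative. Hisamoto and Iwai \cite{HI26a} showed that every klt Fano variety satisfies
\begin{equation}\label{eq-HI}
\MY(X,-K_X)\ge-n\bigl(1-\min\{1,\delta(X)\}\bigr)^2c_1(X)^n,
\end{equation}
with equality exactly for the quasi-\'etale quotients of $\mP(1,\dots,1,p)$. Their sequel \cite{HI26b} treats an equivariant version related to solitons. In this paper we remove the Fano hypothesis, allow every polarization, and replace the right side of \eqref{eq-HI} by a sharper term. Set
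\begin{gather*}
s\coloneqq\frac{c_1(X)\cdot L^{n-1}}{L^n},\qquad
\sP\coloneqq s^2-\frac{c_1(X)^2\cdot L^{n-2}}{L^n},\\
\sC=\sC(X,L)\coloneqq\max\Bigl\{0,\ \sup_\Phi\frac{-M^{\NA}(\Phi)}{\|\Phi\|_2}\Bigr\}.
\end{gather*}
By the Hodge index theorem $\sP\ge0$, with equality only if $c_1(X)\equiv sL$. In the definition of $\sC$, which goes back to Donaldson \cite{Don05}, $\Phi$ runs over the nontrivial normal ample test configurations and $M^{\NA}$ is the non-Archimedean K-energy. The number $\sC$ is finite, and it vanishes exactly when $(X,L)$ is K-semistable.

\begin{thm}\label{thm-main}
Let $X$ be a projective klt variety of dimension $n\ge2$ and let $L$ be an ample $\Q$-Cartier divisor. Then
\begin{equation}\label{eq-main}
\MY(X,L)\ge-\frac{\sC^2+n^2\sP}{n+2}\,L^n .
\end{equation}
Equality holds if and only if there is a finite quasi-\'etale cover $\widehat X\to X$ of one of the following two types.
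\begin{enumerate}
\item $\widehat X$ is an abelian variety.
\item $\widehat X$ is a Bochner bundle $f\colon\widehat X\to Y$ over a ball quotient of dimension $q$, where $0\le q\le n$, and the pull-back of $L$ is numerically proportional to $-K_{\widehat X}+\frac{n+2}{q+1}f^*K_Y$.
\end{enumerate}
\end{thm}

A Bochner bundle is a bundle of weighted projective spaces whose transition maps have a prescribed triangular form (Definition \ref{def-Bochner}). For $q=0$ it is an arbitrary weighted projective space, and for $q=n$ it is a ball quotient.

To compare with \eqref{eq-HI}, let $\sigma\coloneqq\inf_\Phi M^{\NA}(\Phi)/\|\Phi\|_{\min}$ be the stability threshold of $(X,L)$.

\begin{cor}\label{cor-main}
In the setting of Theorem \ref{thm-main},
\[
\MY(X,L)\ge-n\Bigl(\min\{0,\sigma\}^2+\frac n{n+2}\sP\Bigr)L^n .
\]
If $X$ is Fano and $L=-K_X$, then
\[
\frac{\MY(X,-K_X)}{c_1(X)^n}\ge-\frac{\sC^2}{n+2}\ge-n\bigl(1-\min\{1,\delta(X)\}\bigr)^2 .
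\]
\end{cor}

The shape of \eqref{eq-main} is suggested by the Chern--Weil formula of \cite{CO75}. For smooth $X$, that formula gives \eqref{eq-main} once one knows Donaldson's conjecture that $\sC$ is the infimum of the Calabi functional. This was observed for Fano manifolds in \cite[Section 4]{HI26a}; see \cite{His26,LW26} for recent work on the conjecture. The new contents of Theorem \ref{thm-main} are the singular case and the description of equality. Our proof uses neither Donaldson's conjecture nor the theory of cscK metrics.

Compact manifolds carrying a Bochner-flat metric were classified in \cite{Kam94,Bry01}, and a klt version appears in \cite{KB26}. No metric is given in our situation, and even for smooth $X$ equality does not imply that a Bochner-flat metric exists (Example \ref{ex-bundles}).

Let us describe the proof. We combine Tian's canonical extension \cite{Tian92} with Simpson's Higgs sheaf \cite{Sim88} to obtain a graded object of rank $n+2$. As in \cite{Lan04,IMM24,HI26a}, the Bogomolov--Gieseker inequality reduces the problem to an estimate for slopes. The estimate we need (Theorem \ref{thm-slope}) is a sharp bound for the sum of the squares of all slopes, whereas the one used in \cite{HI26a} bounds the minimal slope. Its main ingredient is a Hermitian metric on the canonical extension, defined by a pointwise concave maximization (Section \ref{sec-curv}). The resulting inequality is linear in the Ricci form, so it survives the $L^1$-small errors caused by singularities. In Section \ref{sec-test} we relate it to test configurations.

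\medskip
\noindent{\bfseries Notation and conventions.}
We work over $\C$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that $\Ric(\omega)\in c_1(X)$, and $t_+=\max\{t,0\}$. The symbol $\fint$ denotes an average. Given a K\"ahler metric, we identify real $(1,1)$-forms with Hermitian endomorphisms. Slopes are normalized as $\mu(\mathcal E)=c_1(\mathcal E)L^{n-1}/(\operatorname{rk}\mathcal E\cdot L^n)$. All statements are invariant under scaling of $L$, so we assume that $L$ is very ample.

\section{Preliminaries}

\subsection{Canonical extension sheaf}\label{subsec-ext}
The class $c_1(L)$ defines a locally split extension
\[
0\longrightarrow\cO_X\longrightarrow\sV\longrightarrow\cT_X\longrightarrow0,
\]
compatible with quasi-\'etale covers \cite[Section 4]{GKP22}. We denote by $\ee\in H^0(X,\sV)$ the image of $1$. Let $\mu_0\ge\dots\ge\mu_n$ be the Harder--Narasimhan slopes of $\sV$, repeated according to rank. There is a unique $b\ge0$ with $\sum_i(-b-\mu_i)_+=b$. Set
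\[
x_i\coloneqq\max\{\mu_i,-b\}\quad(0\le i\le n),\qquad x_{n+1}\coloneqq-b,\qquad|x|^2\coloneqq\sum_{i=0}^{n+1}x_i^2 .
\]
Then $\sum x_i=\sum\mu_i=s$.

\subsection{Orbifold second Chern classes}
For a reflexive sheaf $\mathcal E$, put $\chi_2(\mathcal E)\coloneqq(c_1(\mathcal E)^2-2\widehat c_2(\mathcal E))\cdot L^{n-2}$. Thus
\begin{equation}\label{eq-MY-chi}
\MY(X,L)=(s^2-\sP)L^n-(n+1)\chi_2(\sV).
\end{equation}
Recall that $X$ is \emph{maximally quasi-\'etale} if $\widehat\pi_1(X_{\reg})\cong\widehat\pi_1(X)$. This can be achieved by a finite quasi-\'etale cover, and then every projective representation of $\pi_1(X_{\reg})$ factors through $\pi_1(X)$. These facts and (F1)--(F3) below are in \cite[Section 2]{IMM24}.

\begin{itemize}
\item[(F1)] If $\mathcal F\subset\mathcal E$ is saturated, then $\chi_2(\mathcal E)\le\chi_2(\mathcal F)+\chi_2((\mathcal E/\mathcal F)^{\vee\vee})$. In case of equality, the inclusion is locally split outside a subset of codimension at least $3$.
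\item[(F2)] The form $D^2\cdot L^{n-2}$ is negative semidefinite on $\Q$-Weil divisors with $D\cdot L^{n-1}=0$. Its null vectors are $\Q$-Cartier and numerically trivial.
\item[(F3)] A semistable reflexive Higgs sheaf $\mathcal E$ of rank $r$ satisfies $\chi_2(\mathcal E)\le\frac1rc_1(\mathcal E)^2\cdot L^{n-2}$. If equality holds and $X$ is maximally quasi-\'etale, then $\operatorname{End}\mathcal E$ is locally free.
\item[(F4)] A stable reflexive sheaf with zero Higgs field and with equality in (F3) is locally free and projectively unitary flat on $X_{\reg}$; see \cite[Proposition 1.6]{GKP22} and \cite[Theorem 6.1]{GP26}.
\end{itemize}

\subsection{Test configurations}\label{subsec-NA}
We follow \cite{BHJ17,BHJ19,BJ23}. A normal ample test configuration is identified with a function
\[
\Phi(\xi)=\max_i\{\lambda_i-\xi(\sigma_i)/m\}
\]
on divisorial valuations $\xi$, the trivial one included. Here $\lambda_i\in\Q$, and the sections $\sigma_i\in H^0(X,mL)$ have no common zero. These functions form the set $\cH^{\NA}(L)$. The associated filtration is
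\[
F^{m\lambda}H^0(X,mL)=\{\sigma:\xi(\sigma)\ge m(\lambda-\Phi(\xi))\text{ for all }\xi\}.
\]
It suffices to test the finitely many valuations given by the components of the central fibre, which carry the probability measure $\MA(\Phi)$.

The limit distribution of the normalized jumping numbers is the Duistermaat--Heckman measure $\DHm_\Phi$. Its mean is $E^{\NA}(\Phi)$, its central $L^p$-norm is $\|\Phi\|_p$, and the top of its support is $\sup\Phi$. The quantities $J(\Phi)=\sup\Phi-E^{\NA}(\Phi)$, $\|\Phi\|_1$ and $\|\Phi\|_{\min}$ are comparable, with constants depending only on $n$. The Monge--Amp\`ere energy is convex along the ray $\frac1m\log\sum e^{mt\lambda_i}|\sigma_i|^2$, with slope $E^{\NA}(\Phi)$ at infinity.

The energy of a measure is $\|\sm\|_L=\sup_\Phi(E^{\NA}(\Phi)-\int\Phi\,d\sm)$. For $\sm=\MA(\Phi)$ the supremum is attained at $\Phi$ and equals $\|\Phi\|_{\min}$. Moreover, $M^{\NA}(\Phi)$ is the sum of $\int A_X\,d\sm$ and the derivative of $\|\sm\|_L$ in the direction $K_X$, where $A_X$ is the log discrepancy. The H\"older estimate for this derivative \cite[Theorems 2.12 and 2.15]{BJ23} gives
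\begin{equation}\label{eq-BJ}
\eps\int A_X\,d\sm+\|\sm\|_L-\|\sm\|_{L-\eps K_X}=\eps M^{\NA}(\Phi)+o(\eps)\|\Phi\|_{\min}
\end{equation}
as $\eps\to0$, uniformly in $\Phi$. By \cite[Theorem B]{BJ23} the threshold $\sigma$ is finite, and hence so is $\sC$.

\subsection{Bochner bundles}
Let $n=p+q$ and $\C^{p+1}=\bigoplus_{j=1}^k\C^{r_j}$. Give the block $z_j\in\C^{r_j}$ a positive integral weight $d_j$, with $d_1\ge\dots\ge d_k$. We assume that the resulting weighted projective space $\mP$ is well formed, with $d_1=1$ if $p=0$. Let $\B^q$ be the unit ball, and let $\Gamma\subset\operatorname{Aut}(\B^q)$ be a torsion-free cocompact lattice. We write $J_\gamma$ for the Jacobian determinant of $\gamma\in\Gamma$.

\begin{defn}\label{def-Bochner}
A \emph{Bochner bundle} is a quotient $(\B^q\times\mP)/\Gamma\to\B^q/\Gamma$, where each $\gamma\in\Gamma$ acts by $(w,[z])\mapsto(\gamma w,[z'])$ with
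\begin{equation}\label{eq-transition}
z_j'=J_\gamma(w)^{1/(q+1)}U_{\gamma,j}\,z_j+Q_{\gamma,j}(w;z_{j+1},\dots,z_k).
\end{equation}
Here $U_{\gamma,j}$ is a constant unitary matrix, and $Q_{\gamma,j}$ is a weighted homogeneous polynomial map of degree $d_j$ with coefficients holomorphic in $w$.
\end{defn}

\section{Miyaoka--Yau inequality for polarized klt varieties}

\subsection{Proof of Theorem \ref{thm-main}}
The following slope estimate is proved in Sections \ref{sec-curv} and \ref{sec-test}.

\begin{thm}\label{thm-slope}
With the notation of Subsection \ref{subsec-ext},
\[
|x|^2\le\frac{s^2}{n+1}+\frac{n-1}{n+2}\,\sP+\frac{\sC^2}{(n+1)(n+2)}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Here we prove the inequality and the necessity of (1) or (2). Sufficiency is Proposition \ref{prop-sharp}.

\begin{step}[Proof of inequality \eqref{eq-main}]
Let $\sV'\subset\sV$ be the term of the Harder--Narasimhan filtration collecting the slopes $\ge-b$. Put $\cN=\sV/\sV'$ and $q=\operatorname{rk}\cN$. Then $q=0$ if and only if $b=0$. All slopes of $\cN$ are negative, so $\ee$ lies in $\sV'$ and $\cN^\vee\subset\Omega_X^{[1]}$.

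Choose a filtration $0=\sV_0\subset\dots\subset\sV_k=\sV'$ with stable quotients of nonincreasing slopes, and let $\cG_1,\dots,\cG_k$ be their reflexive hulls. Put $\cG_{k+1}=\cN^{\vee\vee}\oplus\cO_X$. By the choice of $b$, its slope is $-b$. We give $\cG_{k+1}^\vee=\cN^\vee\oplus\cO_X$ the Higgs field $(\alpha,g)\mapsto(0,1)\otimes\alpha$. Every nonzero saturated invariant subsheaf contains $\cO_X$, and every nonzero torsion-free quotient of $\cN^\vee$ has slope $>b$. Hence this Higgs sheaf is stable.

Let $r_j=\operatorname{rk}\cG_j$. Then $\sum_{j\le k+1}r_j=n+2$ and $\sum r_j\mu(\cG_j)^2=|x|^2$. Define classes $D_j$ by
\[
\frac{c_1(\cG_j)}{r_j}=\mu(\cG_j)L+\frac{c_1(X)-sL}{n+2}+D_j .
\]
They satisfy $D_j\cdot L^{n-1}=0$ and $\sum r_jD_j=0$. By (F1)--(F3),
\begin{equation}\label{eq-Langer}
\begin{aligned}
\chi_2(\sV)\le\sum_j\frac{c_1(\cG_j)^2L^{n-2}}{r_j}
&=\Bigl(|x|^2-\frac{\sP}{n+2}\Bigr)L^n+\sum_jr_jD_j^2L^{n-2}\\
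&\le\Bigl(|x|^2-\frac{\sP}{n+2}\Bigr)L^n.
\end{aligned}
\end{equation}
Together with \eqref{eq-MY-chi} and Theorem \ref{thm-slope}, this gives \eqref{eq-main}.
\end{step}

\begin{step}[The singularities in the equality case]
Suppose that equality holds in \eqref{eq-main}. Then the two ends of \eqref{eq-Langer} agree. This is the only consequence we use, and it is preserved by quasi-\'etale covers. We may therefore assume that $X$ is maximally quasi-\'etale, and make the choices of Step 1 on this $X$. Let $\widetilde X$ be its topological universal cover.

By (F3), the direct summand $\cN^{\vee\vee}$ of $\operatorname{End}\cG_{k+1}$ is locally free. Put $M=-c_1(\cN)/(q+1)$ and $a_j=\mu(\cG_j)+b\ge0$. By (F2), $\det\cG_j$ is $\Q$-Cartier for $j\le k$, and
\begin{equation}\label{eq-classes}
c_1(\cG_j)\equiv r_j(a_jL-M),\qquad c_1(X)\equiv\Bigl(\sum_{j\le k}r_ja_j\Bigr)L-(n+2)M.
\end{equation}
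By (F4), on $\widetilde X$ we have $\cG_j\cong\cA_j^{\oplus r_j}$ for $\Q$-line bundles $\cA_j$.

\begin{claim}
The variety $X$ has quotient singularities, and the $\sV_j$ are orbifold subbundles of $\sV$.
\end{claim}

\begin{proof}
A small neighbourhood of any point has a Stein quasi-\'etale cover $U$ on which $\cN^{\vee\vee}$ and the $\cA_j$ become free. By (F1), outside a set $B\subset U$ of codimension at least $3$, the pull-back of $\sV$ is an iterated extension of free sheaves. Since $U$ is Cohen--Macaulay, $H^1(U\setminus B,\cO)=0$. The filtration therefore splits on $U\setminus B$, and by reflexivity on $U$. So $\cT_U$ is locally free, and $U$ is smooth by \cite[Theorem 6.1]{GKKP11}.
\end{proof}

From now on we regard $X$ as an orbifold and fix an orbifold K\"ahler form $\omega\in c_1(L)$.
\end{step}

\begin{step}[The period map]
If $q>0$, then $\cG_{k+1}^\vee$ is a stable system of Hodge bundles of ranks $(q,1)$ with vanishing discriminant. By Simpson's theorem (\cite[Sections 8 and 9]{Sim88}; see \cite{GKPT20} for klt spaces), it comes from a projective variation of Hodge structure with monodromy in $PU(q,1)$. The monodromy factors through $\pi_1(X)$. We obtain an equivariant holomorphic map
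\[
\varpi\colon\widetilde X\longrightarrow\B^q
\]
whose differential is the surjection $\cT_X\to\cN$. The class $M$ is represented by $\omega_\B=-\varpi^*dd^c\log(1-|w|^2)$. Thus $M$ is nef, $M^{q+1}=0$ and $M^qL^{p}>0$, where $p=n-q$. If $q=0$, let $\varpi$ be the constant map.

\begin{claim}
Either $X$ is a quasi-\'etale quotient of an abelian variety, or $a_j>0$ for all $j\le k$.
\end{claim}

\begin{proof}
Assume first that $q=0$. If all $a_j$ vanish, then $c_1(X)\equiv0$ and $\widehat c_2(X)L^{n-2}=0$, so \cite{LT18} applies. Otherwise $X$ is Fano. It is then simply connected \cite{Tak00} and has no nontrivial quasi-\'etale cover, so every numerically trivial $\Q$-line bundle on $X$ is trivial. If $a_k=0$, we get a surjection $\sV\to\cO_X$. It either splits the canonical extension or gives a nonzero reflexive $1$-form, and both are impossible.

Now assume that $q>0$. Let $\sV''$ be the term of the filtration formed by the pieces with $a_j>0$, and let $r$ be its rank. The remaining pieces have negative slope, so the nowhere vanishing section $\ee$ lies in $\sV''$. The $\cG_j$ are projectively flat. The vanishing of $c_r(\sV'')$ therefore reads $\prod_{a_j>0}(a_jL-M)^{r_j}=0$ in $H^*(X,\Q)$. Two coprime binary forms of degrees $r$ and $q+1$ generate all forms of degree $r+q$. Since $M^{q+1}=0$, we get $L^{r+q}=0$. Hence $r+q\ge n+1$, that is, $\sV''=\sV'$.
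\end{proof}

Assume from now on that all $a_j$ are positive. Since $X$ is compact, paths in $\B^q$ lift along the orthogonal complement of the foliation $\mathcal F=\sV'/\cO_X$. Thus $\varpi$ is a $C^\infty$ fibre bundle of orbifolds with connected fibres. If $p=0$, then $X$ is a ball quotient and we are done by \eqref{eq-classes}.

Let $p\ge1$. For small rational $\eta>0$ we have $(a_jL-M)(M+\eta L)^{n-1}>0$, because the first term has order $\eta^{p-1}$ and the second is $O(\eta^p)$. Hence $\mathcal F$ is ample on a general complete intersection curve for $M+\eta L$. By \cite{BM16,KST07} it has an algebraic leaf. As $\mathcal F$ is regular, this leaf is compact. By \eqref{eq-classes} it is a klt Fano variety, hence simply connected. So $\varpi$ is proper with Fano fibres.

It follows that $\Gamma=\pi_1(X)$ acts properly and cocompactly on $\B^q$. The stabilizer of a point acts freely on a klt Fano variety, and is therefore trivial. We obtain a morphism $f\colon X\to Y=\B^q/\Gamma$ to a smooth ball quotient, with $(q+1)M=f^*K_Y$. The assertion on $L$ in (2) now follows from \eqref{eq-classes}.
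\end{step}

\begin{step}[The universal cover]
Write $a_j=cd_j$, where the $d_j$ are positive integers with greatest common divisor $1$. For $i,j\le k$, the orbifold Higgs bundle
\[
(\cG_i\otimes\cG_{k+1}^\vee)^{\otimes d_j}\oplus(\cG_j\otimes\cG_{k+1}^\vee)^{\otimes d_i}
\]
is polystable with vanishing discriminant, since both summands have $c_1/\operatorname{rk}\equiv cd_id_jL$. By (F3) and the local freeness of $\cG_{k+1}$, the sheaf $\cA_i^{d_j}\otimes\cA_j^{-d_i}$ is invertible on $\widetilde X$. It is numerically trivial on the Fano fibres. So it is pulled back from $\B^q$, and is trivial. Hence $\cA_j\cong\cA^{d_j}$ for a single orbifold line bundle $\cA$, ample on the fibres.

Kodaira vanishing on the fibres gives $H^1(\widetilde X,\cA^d)=0$ for $d\ge0$. Thus $\sV'\cong\bigoplus_j(\cA^{d_j})^{\oplus r_j}$ on $\widetilde X$, compatibly with the filtration. The components $(z_1,\dots,z_k)$ of $\ee$ have no common zero. They define a finite $\C^*$-equivariant map
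\[
\cA^{-1}\setminus\{\text{zero section}\}\longrightarrow\B^q\times(\C^{p+1}\setminus\{0\}).
\]
Over a fibre $F$ of $\varpi$, its Jacobian is a nonzero section of $K_F\otimes\det\sV'\cong\cO_F$. So the map is unramified. The target is simply connected, so it is an isomorphism. Therefore $\widetilde X\cong\B^q\times\mP$ as orbifolds, with $\cA=\cO(1)$. The space $\mP$ is well formed because $X$ has no isotropy in codimension one.
\end{step}

\begin{step}[The action of $\Gamma$]
A power $\cA^N$ is isomorphic to the pull-back of $NcL$, so $\cA$ has a metric of curvature $c\,\omega$. Each $\gamma\in\Gamma$ lifts to an isometry of $\cA$. By (F4) and \eqref{eq-classes}, $\cG_j$ has a metric of curvature $(a_j\omega-\omega_\B)\operatorname{Id}$ on $X$. We choose the isomorphism $\cG_j\cong\cA^{d_j}\otimes\C^{r_j}$ in Step 4 so that this metric is $(1-|w|^2)^{-1}$ times the standard one.

Since $\gamma$ preserves $\ee$ and the filtration, $\gamma^*z_j=\sum_{l\ge j}B_{jl}z_l$, where $B_{jl}$ is a matrix of sections of $\cA^{d_j-d_l}$. For $l>j$ its entries involve only variables of weight less than $d_j$. Since $\gamma$ preserves the metric of $\cG_j$, and
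\[
|J_\gamma|^{2/(q+1)}=\frac{1-|\gamma w|^2}{1-|w|^2},
\]
the holomorphic matrix $J_\gamma^{-1/(q+1)}B_{jj}$ is unitary, hence constant. This is \eqref{eq-transition}.
\end{step}
\end{proof}

\subsection{Examples and sharpness}
For an orbifold K\"ahler metric $\omega\in c_1(L)$, let $S=\tr_\omega\Ric(\omega)$ and $\Cal(\omega)^2=\fint(S-ns)^2$. Let $\mathrm B(\omega)$ be its Bochner tensor. Chern--Weil theory gives (see \cite{CO75} and \cite[Section 4]{HI26a})
\[
\frac{\MY(X,L)}{L^n}=\frac{n+1}{n(n-1)}\fint|\mathrm B(\omega)|^2-\frac{n}{(n-1)(n+2)}\fint\Bigl|\Ric(\omega)-\frac Sn\omega\Bigr|^2 .
\]
Since $\fint(S^2-|\Ric(\omega)|^2)=n(n-1)(s^2-\sP)$, this becomes
\begin{equation}\label{eq-CW}
\frac{\MY(X,L)}{L^n}=\frac{n+1}{n(n-1)}\fint|\mathrm B(\omega)|^2-\frac{\Cal(\omega)^2+n^2\sP}{n+2}.
\end{equation}

\begin{lem}[cf.\ \cite{Don05}]\label{lem-Don}
If $X$ has quotient singularities, then $\Cal(\omega)\ge\sC$ for every orbifold K\"ahler metric $\omega\in c_1(L)$.
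\end{lem}

\begin{proof}
We check that Donaldson's argument applies. After base change, we may assume that a given $\Phi$ has reduced central fibre. For divisible $m$, take an $L^2$-orthonormal basis $(\sigma_i)$ of $H^0(X,mL)$ adapted to the filtration, with weights $m\lambda_i$. The mean of the $\lambda_i$ is $\bar\lambda=E^{\NA}(\Phi)-M^{\NA}(\Phi)/2m+O(m^{-2})$.

Let $\nu_m$ be the Bergman probability measure, and let $\nu_m'$ be the normalized volume form of the induced Fubini--Study metric. The functions $H_m=\sum(\lambda_i-\bar\lambda)|\sigma_i|^2/\sum|\sigma_i|^2$ are uniformly bounded. They satisfy $\int H_m\,d\nu_m=0$ and $\int H_m^2\,d\nu_m\le\|\Phi\|_2^2+o(1)$. Convexity of the energy gives $E^{\NA}(\Phi)-\bar\lambda\ge\int H_m\,d\nu_m'$.

By \cite[Theorem 1.4]{DLM06}, the usual Bergman expansion holds at distance at least $m^{-1/3}$ from the singular set. There the densities of $\nu_m$ and $\nu'_m$ with respect to $\omega^n/L^n$ are $1+(S-ns)/2m+O(m^{-2})$ and $1+O(m^{-2})$. The remaining set has volume $O(m^{-4/3})$. Since both measures have total mass one, they give it mass $o(1/m)$. Hence
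\[
M^{\NA}(\Phi)\ge-\fint H_m(S-ns)+o(1)\ge-\Cal(\omega)\|\Phi\|_2+o(1).\qedhere
\]
\end{proof}

\begin{prop}\label{prop-sharp}
In cases $(1)$ and $(2)$ of Theorem \ref{thm-main}, equality holds in \eqref{eq-main}.
\end{prop}

\begin{proof}
Pulling back a test configuration along a quasi-\'etale cover preserves $M^{\NA}$ and $\DHm$, so $\sC(X,L)\le\sC(\widehat X,L)$. We may thus assume $X=\widehat X$. By \eqref{eq-main}, \eqref{eq-CW} and Lemma \ref{lem-Don}, it suffices to find metrics in $c_1(L)$ with $\fint|\mathrm B|^2$ arbitrarily small. This is clear for abelian varieties.

Let $X$ be a Bochner bundle. Two maps \eqref{eq-transition} inducing the same automorphism differ by a weighted scalar of modulus one. So $\Gamma$ acts on the Hermitian metrics of $\cO(1)$, and the curvature of an invariant metric defines a class on $X$. The form $dw\wedge dz$ is multiplied by $J_\gamma^{(n+2)/(q+1)}$ and a constant of modulus one. Hence this class is a positive multiple of $-K_X+\frac{n+2}{q+1}f^*K_Y$.

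Conjugate the action by $z_j\mapsto t^{e_j}z_j$, where $e_1\gg\dots\gg e_k>0$. We obtain a locally trivial family of compact orbifolds $X_t$, with $X_t\cong X$ for $t\ne0$, and with all $Q_{\gamma,j}=0$ for $t=0$. On $X_0$, the function $r$ defined by
\[
\sum_jr^{-2d_j}|z_j|^2=1-|w|^2
\]
is an invariant metric on $\cO(-1)$. Its unit circle bundle is an open subset of the unit sphere of $\C^{n+1}$. So $dd^c\log r^2$ is K\"ahler, and it is Bochner-flat by Webster's theorem \cite{Web77}. Extend $r$ to an invariant metric on the family by a partition of unity. For small $t\neq0$, its curvature gives the required metrics on $X$, up to scale.
\end{proof}

\begin{ex}\label{ex-bundles}
Let $Y$ be a curve of genus at least $2$ and let $\Theta$ be a theta characteristic. Give the summands of $\Theta^{\oplus n}$ any well-formed weights. Then $\operatorname{Proj}_Y\operatorname{Sym}(\Theta^{\oplus n})$ is a Bochner bundle. It is not Fano, and it is singular unless all weights equal $1$.

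If $E$ is a nonsplit extension of $\cO_Y$ by $\cO_Y$, then $\mP(E)$ is a smooth Bochner bundle. It has no Bochner-flat metric. Indeed, such a metric would be locally symmetric \cite{Kam94,Bry01}, which would make $E$ polystable.
\end{ex}

\subsection{The Fano case}

\begin{proof}[Proof of Corollary \ref{cor-main}]
On a polarized manifold we have $\|\Phi\|_{\min}\le\sqrt{n(n+2)}\,\|\Phi\|_2$ by \cite[Claim 4.5]{HI26a}. This extends to $X$: pull $\Phi$ back to a resolution and add a small ample class, under which both norms vary continuously. Hence $\sC^2\le n(n+2)\min\{0,\sigma\}^2$. If $L=-K_X$, then $\sP=0$, and $\sigma\ge\delta(X)-1$ by \cite{BJ23}.
\end{proof}

In particular, equality in \eqref{eq-HI} forces $\widehat X$ to be a weighted projective space, and the formulas of \cite[Example 3.9]{HI26a} then single out $\mP(1,\dots,1,p)$. For all other weighted projective spaces, \eqref{eq-HI} is strict while \eqref{eq-main} is an equality.

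\section{A curvature estimate for the canonical extension}\label{sec-curv}

In this section $(Z,\omega)$ is a compact K\"ahler manifold of dimension $n$, and $V$ is the extension of $T_Z$ by $\cO_Z$ with class $\{\omega\}$. Slopes and the number $s$ refer to $\{\omega\}$. Fix a filtration $0=V_0\subset\dots\subset V_k=V$ by saturated subsheaves, with quotients of ranks $r_j$, and real weights $a_1>\dots>a_k>0$. Put $\alpha_1=\sum r_ja_j$, $\alpha_2=\sum r_ja_j^2$ and
\begin{equation}\label{eq-Q}
\mathcal Q\coloneqq2\sum_jr_ja_j\,\mu(V_j/V_{j-1})-\alpha_2+\frac{(\alpha_1-s)^2}{n+2}-\frac{s^2}{n+1}.
\end{equation}

\begin{prop}\label{prop-curv}
There is a Hermitian endomorphism $W$ of $T_Z$, defined on a dense Zariski open set and bounded in terms of $n$, $|s|$ and $\alpha_1$ only, such that
\[
n(n+2)\mathcal Q\le\fint\Bigl(2\langle W,\Ric(\omega)-s\omega\rangle-|W|^2-(\tr W)^2\Bigr).
\]
\end{prop}

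\begin{proof}
\setcounter{step}{0}
\begin{step}[Construction of a metric on $V$]
Write locally $\omega=dd^c\varphi$ and $g=(\varphi_{i\bar j})$. The potential $\varphi$ determines a local holomorphic splitting $V=\cO\ee\oplus T_Z$, such that $\vartheta(c\ee+X)=c+\partial\varphi(X)$ is a global smooth linear form on $V$. We identify $H=\ker\vartheta$ with $T_Z$. We regard $g$ and $\Ric$ as Hermitian forms on $V$ with $\ee$ in their kernel.

Let $c_j=a_j-a_{j+1}>0$, where $a_{k+1}=0$. At a point where the $V_j$ are subbundles, consider
\[
\mathcal B(h)=\sum_jc_j\log\det(h|_{V_j})-h(\ee,\ee)
\]
on the convex set of positive Hermitian forms $h$ with $h|_H=g$. Determinants are taken in local holomorphic frames. The function $\mathcal B$ is strictly concave. It tends to $-\infty$ at the boundary, and also at infinity, because the entries of $h$ are $O(1+h(\ee,\ee))$. So it has a unique maximizer $h$, which depends smoothly on the point and on the flag.

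Let $\psi=\mathcal B(h)$. On a modification of $Z$ where the $V_j$ become subbundles, $e^\psi$ is a smooth metric on the $\R$-line bundle $\sum c_j\det V_j$. With $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, it follows that
\begin{equation}\label{eq-degree}
n\sum_jr_ja_j\,\mu(V_j/V_{j-1})=\fint-\Delta\psi .
\end{equation}

Take an $h$-orthonormal basis $(\epsilon_i)$ adapted to the filtration, and let $\Sigma=\sum a_{j(i)}\,\epsilon_i\otimes\bar\epsilon_i$, where $j(i)$ is the level of $\epsilon_i$. Since $h$ is a critical point, $\Sigma-\ee\otimes\bar\ee$ annihilates all Hermitian forms vanishing on $H$. Hence
\[
\Sigma=U+\ee\otimes\bar\ee,\qquad U\in H\otimes\overline H .
\]
Here $U\ge0$, being the image of $\Sigma$ modulo $\ee$. Diagonalize $U=\sum u_i\,e_i\otimes\bar e_i$ in a $g$-orthonormal basis of $H$, and put $f=h(\ee,\ee)$. Computing the trace and the norm of $\Sigma$ with respect to $h$, we get
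\begin{equation}\label{eq-moments}
\alpha_1=\tr U+f,\qquad\alpha_2=|U|^2+2\sum_iu_i|h(e_i,\ee)|^2+f^2 .
\end{equation}
\end{step}

\begin{step}[The pointwise estimate]
We claim that
\begin{equation}\label{eq-pointwise}
-\Delta\psi\le\langle U,\Ric\rangle-\frac{n+2}2\bigl(|U|^2+f^2\bigr)+\alpha_1f+\frac n2\alpha_2 .
\end{equation}
Choose coordinates centred at the given point, and a potential, with $\varphi=|z|^2+O(|z|^4)$ and $e_i=\partial/\partial z^i$ at $0$. Then $\vartheta=\vartheta_0+\sum\bar z^ldz^l+O(|z|^3)$. At $0$ we can write $h=g+\vartheta_0\otimes\bar\gamma_0+\gamma_0\otimes\bar\vartheta_0$, where $\gamma_0(e_i)=h(e_i,\ee)$ and $\gamma_0(\ee)=f/2$. Consider the competitor
\[
\tilde h=g+\vartheta\otimes\bar\gamma+\gamma\otimes\bar\vartheta,\qquad
\gamma=\gamma_0+\sum_lz^l\gamma_l+\sum_l\Bigl(u_l-\frac f2\Bigr)\bar z^l\,dz^l .
\]
Here $\gamma_0$, $u_l$ and $f$ are frozen at $0$, and the constant linear forms $\gamma_l$ are chosen below. We have $\tilde h|_H=g$. So $\mathcal B(\tilde h)\le\psi$ near $0$, with equality at $0$. The function $\tilde h(\ee,\ee)$ is affine, and curvature decreases in subbundles. Therefore, at $0$,
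\[
-\Delta\psi\le-\Delta\mathcal B(\tilde h)\le\langle\Sigma,\mathcal K\rangle=\sum_iu_i\mathcal K(e_i,e_i)+\mathcal K(\ee,\ee),
\]
where $\mathcal K$ is the mean curvature form of $\tilde h$:
\[
\mathcal K(X,X)=-\sum_l\partial_l\partial_{\bar l}\tilde h(X,X)+\sum_l\bigl|\partial_l\tilde h(X,\cdot)\bigr|_h^2 .
\]

At $0$ we compute
\begin{align*}
\sum_l\partial_l\partial_{\bar l}\tilde h&=-\Ric+\sum_l(2u_l-f)\,dz^l\otimes\overline{dz^l},\\
\partial_l\tilde h&=\Bigl(\bigl(u_l-\tfrac f2\bigr)\vartheta_0+\gamma_0\Bigr)\otimes\overline{dz^l}+\gamma_l\otimes\bar\vartheta_0 .
\end{align*}
Choose $\gamma_l$ so that $\partial_l\tilde h(X,\cdot)$ vanishes on the $h$-orthogonal complement of $H$ for every $X$. Its norm is then the norm of its restriction to $H$, namely $|(u_l-f/2)\vartheta_0(X)+\gamma_0(X)|$. Thus
\[
\mathcal K(e_i,e_i)=\Ric(e_i,e_i)-2u_i+f+n|h(e_i,\ee)|^2,\qquad\mathcal K(\ee,\ee)=|U|^2 .
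\]
Consequently
\[
-\Delta\psi\le\langle U,\Ric\rangle-|U|^2+f\tr U+n\sum_iu_i|h(e_i,\ee)|^2,
\]
and \eqref{eq-pointwise} follows from \eqref{eq-moments}.
\end{step}

\begin{step}[Integration]
Put $b'=(\alpha_1-s)/(n+2)$ and $u_*=\frac s{n+1}+b'$. Define $W$ by $U=u_*\operatorname{Id}+W/(n+2)$. It is bounded because $0\le U\le\alpha_1$. By \eqref{eq-moments}, $f=u_*+b'-\tr W/(n+2)$. The right side of \eqref{eq-pointwise} then equals
\begin{multline*}
\frac n2\Bigl(\alpha_2+\frac{s^2}{n+1}-(n+2)b'^2\Bigr)+u_*(S-ns)\\
+\frac{2\langle W,\Ric-s\omega\rangle-|W|^2-(\tr W)^2}{2(n+2)} .
\end{multline*}
Since $\fint S=ns$, the proposition follows from \eqref{eq-degree}.
\end{step}
\end{proof}

\section{Relation of the slopes to test configurations}\label{sec-test}

\subsection{Setup and proof of Theorem \ref{thm-slope}}
Let $\beta$ be a large integer, $\eps=1/\beta$, and $L_0=L-\eps K_X$. Fix Fubini--Study metrics on $L_0$ and $L$, with curvature forms $\theta_0$ and $\theta$. They induce a metric on $K_X=\beta(L-L_0)$, and hence a measure $dV$ with $\Ric(dV)=\beta(\theta_0-\theta)$ on $X_{\reg}$. Let $\pi\colon Z\to X$ be a log resolution with an effective exceptional $\Q$-divisor $D$ such that $\pi^*L-D$ and $\pi^*L_0-D$ are ample. On $Z$ we have
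\[
dV=\prod_i|t_i|^{2k_i}\,dV_Z,\qquad k_i>-1,
\]
where $t_i$ defines the exceptional divisor $E_i$, $|t_i|\le1$, and $dV_Z$ is a smooth volume form.

Let $\cP_0$ and $\cP$ be the sets of bounded $\theta_0$-psh and $\theta$-psh functions. On both, $\MA$ is the Monge--Amp\`ere operator normalized to mass one, and $E$ is its primitive with $E(0)=0$. We write $\|\cdot\|$ for the sup norm. By \cite{EGZ09}, each $u\in\cP_0$ determines a unique $v=v(u)\in\cP$ with
\[
\MA(v)=e^{\beta(v-u)}dV\eqqcolon\sm_u .
\]
The comparison principle gives $\|v(u)-v(u')\|\le\|u-u'\|$, and so
\begin{equation}\label{eq-Lip}
|\log(\sm_u/\sm_{u'})|\le2\beta\|u-u'\|.
\end{equation}

Call $u$ \emph{admissible} if $\MA(u)=\rho_u\sm_u$ with $\log\rho_u$ bounded. For example, $u$ is admissible if $\MA(u)$ is a multiple of $dV$. Writing $y=\rho^{1/n}-1$, we define
\[
\Psi(\rho)=\frac{y^2}2-(n+1)y+\frac{n+1}n(\rho-1)\ \ge\frac{y^2}2,\qquad
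h_\eps=\inf_{u\text{ admissible}}\int\Psi(\rho_u)\,d\sm_u .
\]

Fix weights $a_1>\dots>a_k>0$ for the Harder--Narasimhan filtration of $\sV$, and define $\mathcal Q$ by \eqref{eq-Q}.

\begin{prop}\label{prop-A}
There is a constant $C$ independent of $\eps$ such that
\[
n(n+2)\mathcal Q\le n(n-1)\sP+\frac{2n}{n+1}(\beta+s)^2h_\eps+C\bigl(\sqrt{h_\eps}+\eps\bigr).
\]
\end{prop}

\begin{prop}\label{prop-B}
We have $\limsup_{\eps\to0}2h_\eps/\eps^2\le\sC^2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-slope}]
The two propositions give $n(n+2)\mathcal Q\le n(n-1)\sP+\frac n{n+1}\sC^2$. Let the weight of the piece of slope $\mu$ tend to $(\mu+b)_+$. In the limit $\alpha_1=s+(n+2)b$, and the first sum in \eqref{eq-Q} is $\alpha_2-b\alpha_1$. Hence
\[
\mathcal Q\longrightarrow\alpha_2-2b\alpha_1+(n+2)b^2-\frac{s^2}{n+1}=|x|^2-\frac{s^2}{n+1}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop-A}}
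Fix an admissible $u$ and write $\MA(u)=e^FdV$. We regularize as in \cite{Gue16,DGP24}. Let $F_\eta$ be uniformly bounded smooth functions on $Z$ converging to $F$ almost everywhere as $\eta\to0$. Put $dV_\eta=\prod(|t_i|^2+\eta)^{k_i}dV_Z$. Choose K\"ahler forms $\omega_Z'\in c_1(\pi^*L_0-D)$ and $\omega_Z\in c_1(\pi^*L-D)$. The Aubin--Yau and Yau theorems give K\"ahler forms
\[
\omega'_\eta=(1-\eta)\pi^*\theta_0+\eta\omega_Z'+dd^cu_\eta,\qquad
\omega_\eta=(1-\eta)\pi^*\theta+\eta\omega_Z+dd^cv_\eta
\]
whose normalized volume forms are $\mathrm{const}\cdot e^{F_\eta}dV_\eta$ and $e^{\beta(v_\eta-u_\eta)}dV_\eta$, with $\sup u_\eta=\sup u$. By the uniform estimates and uniqueness in \cite{EGZ09,DP10}, the potentials are uniformly bounded and converge in $L^1$ to $u$ and $v(u)$. The ratio $\rho_\eta$ of the two normalized volume forms is therefore uniformly bounded and converges to $\rho_u$ in measure.

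Traces, norms and averages below refer to $\omega_\eta$. We have
\[
\Ric(\omega_\eta)=\beta(\omega_\eta'-\omega_\eta)-\sum_ik_i\Theta_{i,\eta}+O(\eta)\omega_Z,
\]
where $\Theta_{i,\eta}\in c_1(E_i)$ and $\Theta_{i,\eta}\ge-C\frac{\eta}{|t_i|^2+\eta}\omega_Z$. The Chern--Levine--Nirenberg inequality bounds $\int-\log|t_i|^2\,\omega_Z\wedge\omega_\eta^{n-1}$ uniformly. It follows that $\int\frac\eta{|t_i|^2+\eta}\,\omega_Z\wedge\omega_\eta^{n-1}\to0$. Since also $E_i\cdot\{\omega_\eta\}^{n-1}\to0$, we get $\fint|\Theta_{i,\eta}|\to0$.

The extensions of $T_Z$ with classes $\{\omega_\eta\}$ and $\pi^*c_1(L)$ are isomorphic off $\bigcup E_i$. The isomorphism is given by a logarithmic form, so it and its inverse have at most simple poles. Transport the Harder--Narasimhan filtration and saturate it. The first Chern classes change by exceptional divisors with bounded coefficients. So the slopes converge to the original ones, and Proposition \ref{prop-curv} gives
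\begin{equation}\label{eq-A1}
n(n+2)\mathcal Q\le\fint\Bigl(\frac2{\eps'}\langle W,\Lambda-\operatorname{Id}\rangle-|W|^2-(\tr W)^2\Bigr)+o(1)
\end{equation}
as $\eta\to0$. Here $\eps'=1/(\beta+s)$, and $\Lambda$ is the endomorphism defined by $\omega'_\eta/(1+\eps s)$. The bound on $W$ is independent of $\eps$, $u$ and small $\eta$.

The class of $L_0/(1+\eps s)$ is $L+\eps'(c_1(X)-sL)$. Hence $\fint\tr\Lambda\to n$, and $\det\Lambda=c_\eta\rho_\eta$ for constants $c_\eta$ whose limit is $1-\binom n2\eps'^2\sP+O(\eps^3)$. Put $y=\rho_\eta^{1/n}-1$ and $\tau=\tr W$. For small $\eta$, the arithmetic--geometric mean inequality gives
\begin{align*}
\tr\bigl((\operatorname{Id}-\eps'W)\Lambda\bigr)&\ge n(1+y)\bigl(c_\eta\det(\operatorname{Id}-\eps'W)\bigr)^{1/n}\\
&=(1+y)\Bigl(n-\eps'\tau-\frac{\eps'^2}2\Bigl(|W|^2-\frac{\tau^2}n+n(n-1)\sP+O(\eps)\Bigr)\Bigr).
\end{align*}
So the integrand of \eqref{eq-A1} is at most
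\[
\frac2{\eps'^2}(\tr\Lambda-n-ny)+\frac{2\tau y}{\eps'}-\frac{n+1}n\tau^2+n(n-1)\sP+C(|y|+\eps).
\]
The two terms containing $\tau$ sum to at most $\frac n{n+1}y^2/\eps'^2$. We have $\fint\rho_\eta=1$ and $\fint y^2\le2\fint\Psi(\rho_\eta)$. Letting $\eta\to0$ and taking the infimum over $u$ proves the proposition. \qed

\subsection{A convex functional}
The rest of the paper proves Proposition \ref{prop-B}. We let $u$ descend along a discrete flow and extract a test configuration from it, in the spirit of \cite{DS20}. The functional that decreases is
\[
\bL(u)=\sup_{v\in\cP}\Bigl(E(v)-\eps\log\int e^{\beta(v-u)}dV\Bigr),\qquad u\in\cP_0 .
\]
Up to an energy term, it is a version of the quantized K-energy studied in \cite{DZ25}. It is increasing, and lower semicontinuous under bounded almost everywhere convergence. Concavity of $E$ and Jensen's inequality for $\sm_u$ show that the supremum is attained at $v(u)$, and that
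\begin{equation}\label{eq-concave}
\bL(u')\le\bL(u)+\int(u'-u)\,d\sm_u .
\end{equation}

\begin{lem}\label{lem-convex}
Let $u_t=\max_j(\psi_j+t\lambda_j)$ for finitely many $\theta_0$-psh functions $\psi_j$, one of which is bounded. Then $t\mapsto\bL(u_t)$ is convex.
\end{lem}

\begin{proof}
We use the iteration of Berndtsson and P\u aun \cite{BP10}. Put $u_\zeta=u_{\operatorname{Re}\zeta}$. It suffices to prove the sub-mean inequality on a disc $\mathbb D\subset\C$ with real centre $t$. By \cite{CGZ13} and approximation on projective space, in the definition of $\bL(u_t)$ we may restrict to $v=\frac1{\ell\beta}\log|\sigma|^2$. Here $\sigma$ is a vector of sections of $\ell\beta L$ with no common zero. For a holomorphic extension $\Sigma$ of $\sigma$ to $X\times\mathbb D$, put
\[
I(\Sigma)=\fint_{\mathbb D}\int_X|\Sigma|^{2/\ell}e^{-\beta u_\zeta}dV,\qquad I_0=\int_X|\sigma|^{2/\ell}e^{-\beta u_t}dV .
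\]
We have $\ell\beta L-K_X=(\ell-1)\beta L+\beta L_0$. So $|\Sigma|^{2/\ell-2}e^{-\beta u_\zeta}$ defines a semipositive singular metric on this bundle. Apply the optimal extension theorem \cite{GZ15} on $X^\circ\times\mathbb D$, with $X^\circ\subset X_{\reg}$ affine. It gives an extension $\Sigma'$ of $\sigma$ with
\[
\fint_{\mathbb D}\int_X|\Sigma'|^2|\Sigma|^{2/\ell-2}e^{-\beta u_\zeta}dV\le I_0 .
\]
By this bound and normality, $\Sigma'$ is holomorphic on $X\times\mathbb D$. H\"older's inequality gives $I(\Sigma')\le I_0^{1/\ell}I(\Sigma)^{1-1/\ell}$. Iterating from the constant extension, we reach $I(\Sigma)<I_0+\delta$ for any $\delta>0$.

Put $v_\zeta=\max\{\frac1{\ell\beta}\log|\Sigma|^2,-C\}$ with $C$ large. Then $E(v_\zeta)$ is subharmonic. By the definition of $\bL$ and Jensen's inequality,
\[
E(v)\le\fint_{\mathbb D}E(v_\zeta)\le\fint_{\mathbb D}\bL(u_\zeta)+\eps\log(I_0+\delta).\qedhere
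\]
\end{proof}

\subsection{The discrete flow}

\begin{lem}\label{lem-chi}
There are a constant $C_0\ge1$ and a bounded $C^1$ function $\chi$ on $(0,\infty)$, depending only on $n$, with the following properties. The function $\rho\chi'(\rho)$ is positive and bounded, and
\[
\rho\,\pp(\chi(\rho))-\chi(\rho)\ge\Psi(\rho),\quad\text{where}\quad\pp(w)=w-\kappa(w),\quad\kappa(w)=\frac{w^2}{2+C_0w_+}.
\]
\end{lem}

Note that $\pp$ is concave and increasing.

\begin{proof}
We have $\Psi(1)=\Psi'(1)=0$ and $\Psi''(1)=1$. On $(0,1]$ take $\chi=\rho\Psi'-\Psi=ny-(\frac12-\frac1n)y^2$. Then $\rho\chi'=(1+y)(1-\frac{n-2}{n^2}y)\in(0,1]$. Hence $\chi\ge\log\rho$ and $\rho(1-\chi)\le1$. It follows that $(\pp\circ\chi)'=(1-\chi)\chi'\le\chi'/\rho=\Psi''$. So $\pp\circ\chi\ge\Psi'$ on $(0,1]$, which is the required inequality.

On $[1,\infty)$ the function $\Psi/(\rho-1)$ is bounded. So we can choose $\chi$ smooth and bounded, with $\rho\chi'$ positive and bounded, such that $\chi(1)=0$, $\chi'(1)=1$ and $(\rho-1)\chi\ge\frac32\Psi$. The quotient $\rho\chi^2/((\rho-1)\chi-\Psi)$ is then bounded, and it is $2+O(\rho-1)$ near $1$. Hence it is at most $2+C_0\chi$ for large $C_0$, as required.
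\end{proof}

Fix an integer $B\ge\sup|\chi|$.

\begin{lem}\label{lem-step}
Let $\tau>0$ be small in terms of $n$ and $\beta$. For every admissible $u$ there is an admissible $u'$ with $u'=u+\tau\chi(\rho_{u'})$.
\end{lem}

\begin{proof}
Let $g$ be the inverse of $F\mapsto\chi(e^F)$. Then $g'\ge c$ for some $c=c(n)>0$. Put $K=\|\log\rho_u\|$ and $I=g^{-1}([-K-1,K+1])\subset[-B,B]$. Extend $g|_I$ to a function $\tilde g$ on $\R$ with slope $c$ outside $I$, and let $c'=\sup\tilde g'$. Assume that $2\beta\tau\le\min\{c/2,1/B\}$.

For $u'\in\cP_0$, let $u''\in\cP_0$ solve
\[
\MA(u'')=\exp\Bigl(\frac{c'}\tau(u''-u')+\tilde g\Bigl(\frac{u'-u}\tau\Bigr)\Bigr)\sm_{u'} .
\]
By the comparison principle and \eqref{eq-Lip}, the map $u'\mapsto u''$ has Lipschitz constant at most $1-(c-2\beta\tau)/c'<1$. Its fixed point $u'=u+\tau w$ satisfies $\MA(u')=e^{\tilde g(w)}\sm_{u'}$.

Apply the comparison principle to $u'$ and $u+\tau t$ on the sets $\{w>t\}$ and $\{w<t\}$. Together with \eqref{eq-Lip}, this gives $\|\tilde g(w)\|\le K+2\beta\tau\|w\|$. If $d=\sup\operatorname{dist}(w,I)$ were positive, we would get $1+cd\le2\beta\tau(B+d)$, which is false. So $w$ takes values in $I$, and $w=\chi(\rho_{u'})$.
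\end{proof}

\subsection{Construction of a test configuration}

\begin{lem}\label{lem-extract}
Fix $\eps$ and $\delta>0$. There is $\Phi\in\cH^{\NA}(L_0)$ such that every $\Phi'\in\cH^{\NA}(L)$ with $\Phi'\le\Phi+\eps A_X$ satisfies
\[
h_\eps\le\int\pp\,d\DHm_\Phi-E^{\NA}(\Phi')+4\delta .
\]
\end{lem}

\begin{proof}
We use test curves as in \cite{RWN14} and multiplier ideals as in \cite{BBJ21}. Constants in this proof may depend on $\eps$.

\setcounter{step}{0}
\begin{step}[Descent]
Lemma \ref{lem-step} gives admissible potentials $u_j=u_{j-1}+\tau w_j$ with $w_j=\chi(\rho_{u_j})$. By \eqref{eq-concave}, \eqref{eq-Lip} and Lemma \ref{lem-chi},
\[
\frac{\bL(u_j)-\bL(u_{j-1})}\tau\le\int w_j\,d\sm_{u_j}+C\tau\le\int\pp(w_j)\MA(u_j)-h_\eps+C\tau .
\]
Fix $\tau$ with $C\tau\le\delta$. For $T=N\tau$, put $U_T=u_N$ and $\nu_T=\frac1N\sum_{j\le N}(w_j)_*\MA(u_j)$. Then $\nu_T$ is a probability measure on $[-B,B]$, $\|U_T\|\le BT+O(1)$, and
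\begin{equation}\label{eq-descent}
\bL(U_T)\le T\Bigl(\int\pp\,d\nu_T-h_\eps+\delta\Bigr)+O(1).
\end{equation}
\end{step}

\begin{step}[Envelopes]
For $u\in\cP_0$, let $\env(u)$ be the largest $\theta_0$-psh function below $\min\{0,u\}$. By \cite[Lemma 3.7]{DDL18},
\begin{equation}\label{eq-rooftop}
\MA(\env u)\le\mathbf 1_{\{\env u=0\}}\MA(0)+\mathbf 1_{\{\env u=u\}}\MA(u).
\end{equation}
With the concavity of $E$, this gives $E(\env u)-E(\env u')\le\int(u-u')_+\MA(u')$. Put
\[
\psi_{\lambda,T}=\env(U_T-\lambda T),\qquad f_T(\lambda)=-E(\psi_{\lambda,T})/T.
\]
Summing the last inequality along the sequence $u_j-\lambda j\tau$, we obtain $f_T(\lambda)\le\int(\lambda-w)_+\,d\nu_T(w)+O(1/T)$.

The function $f_T$ is convex. It vanishes for $\lambda\le-B-o(1)$ and has slope one for $\lambda\ge B+o(1)$. Along a subsequence, $\nu_T$ converges to a measure $\nu_\infty$, and $f_T(\lambda)\to\int(\lambda-w)_+\,d\nu$ for a probability measure $\nu$ on $[-B,B]$. Since $\pp$ is concave and increasing, the bound on $f_T$ gives
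\begin{equation}\label{eq-order}
\int\pp\,d\nu_\infty\le\int\pp\,d\nu .
\end{equation}

Let $K=\{\psi_{\lambda,T}=U_T-\lambda T\}$. For $\lambda'>\lambda$ we have $\psi_{\lambda',T}-\psi_{\lambda,T}\le-(\lambda'-\lambda)T\,\mathbf 1_K$. Concavity of $E$ then gives $\MA(\psi_{\lambda,T})(K)\le f_T'(\lambda+)$. By \eqref{eq-rooftop},
\begin{equation}\label{eq-contact}
\liminf_T\MA(0)\bigl(\{\psi_{\lambda,T}=0\}\bigr)\ge\nu\bigl((\lambda,\infty)\bigr).
\end{equation}

Choose rational numbers $-B-1=\lambda_0<\dots<\lambda_l$ with $\nu((\lambda_l,\infty))>0$. Take them so dense that replacing $w$ by $\max\{\lambda_j:\lambda_j<w\}$ lowers $\int\pp\,d\nu$ by less than $\delta$. For large $T$ we have $\sup\psi_{\lambda_j,T}=0$ and $\psi_{\lambda_0,T}=0$. Along a further subsequence, $\psi_{\lambda_j,T}$ converges almost everywhere to a $\theta_0$-psh function $\psi_j$.

By \eqref{eq-contact} and Fatou's lemma, $\MA(0)(\{\psi_j=0\})\ge\nu((\lambda_j,\infty))$. On this contact set, the non-pluripolar measure of $\psi_j$ agrees with $\MA(0)$ \cite{DNT21}. Hence
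\begin{equation}\label{eq-mass}
\int\MA(\psi_j)\ge\nu\bigl((\lambda_j,\infty)\bigr).
\end{equation}

The path $\max_j(\psi_{\lambda_j,T}+t\lambda_j)$ is $0$ at $t=0$ and at most $U_T$ at $t=T$. Apply Lemma \ref{lem-convex} to it and let $T\to\infty$. By \eqref{eq-descent} and \eqref{eq-order}, the path $\tilde u_t=\max_j(\psi_j+t\lambda_j)$ satisfies
\begin{equation}\label{eq-ray}
\bL(\tilde u_t)\le\bL(0)+t\Bigl(\int\pp\,d\nu-h_\eps+\delta\Bigr)\qquad(t\ge0).
\end{equation}
\end{step}

\begin{step}[Algebraic approximation]
For $m$ large and divisible, let $S_j\subset H^0(X,mL_0)$ be the space of sections with $\int_Z|\sigma|^2e^{-m\psi_j}dV_Z<\infty$. By \cite[Theorem 1.1]{DX24} and \eqref{eq-mass},
\[
\dim S_j\ge\bigl(\nu((\lambda_j,\infty))-o(1)\bigr)\,h^0(X,mL_0).
\]
Let $\Phi(\xi)=\max_j(\lambda_j-\xi(S_j)/m)$. Since $S_0=H^0(X,mL_0)$, we have $\Phi\in\cH^{\NA}(L_0)$ and $-B-1\le\Phi\le B$.

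Fix an Okounkov body $\Delta_0$ of $L_0$. The valuation vectors of $S_j$ are $\dim S_j$ lattice points of $m\Delta_0$, so their convex hull has volume at least $\dim S_j-O(m^{n-1})$. The concave transform of $\Phi$ is at least $\lambda_j$ on the interior of $\frac1m$ times this hull, and its distribution is $\DHm_\Phi$ \cite{BC11}. Therefore $\DHm_\Phi([\lambda_j,\infty))\ge\nu((\lambda_j,\infty))-o(1)$. For large $m$, this gives
\begin{equation}\label{eq-DH}
\int\pp\,d\nu\le\int\pp\,d\DHm_\Phi+2\delta .
\end{equation}

Let $\hat u_t$ be the ray of $\Phi$ defined by bases of the $S_j$, and let $v_t$ be a ray of $\Phi'$, as in Subsection \ref{subsec-NA}. By the definition of $S_j$, the integral $\int e^{m(\hat u_t-\tilde u_t)}dV_Z$ is bounded in $t$. With $1/r=1-\beta/m$, H\"older's inequality gives
\[
\Bigl(\int e^{\beta(v_t-\tilde u_t)}dV\Bigr)^r\le C_m\int e^{r\beta(v_t-\hat u_t)}\prod_i|t_i|^{2rk_i}\,dV_Z .
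\]
Since $X$ is klt, $A_Z\le CA_X$. So $A_r\coloneqq rA_X-(r-1)A_Z\ge(1-C(r-1))A_X$. Compute the last integral in logarithmic polar coordinates on a log resolution of all base ideals involved. Its exponential growth rate in $t$ is at most
\[
\sup_\xi\bigl(r\beta(\Phi'-\Phi)-A_r\bigr)(\xi).
\]

We have $\beta(\Phi'-\Phi)\le A_X$. Also $\Phi'-\Phi\le2B+1$, because $\Phi'$ is maximal at the trivial valuation, where $\Phi'\le\Phi$. So the supremum is at most $C(r-1)$, with $C$ independent of $m$ and $\Phi'$. For large $m$, the definition of $\bL$ now gives $\bL(\tilde u_t)\ge t(E^{\NA}(\Phi')-\delta)-o(t)$. Combining this with \eqref{eq-ray} and \eqref{eq-DH} proves the lemma.
\end{step}
\end{proof}

\subsection{Proof of Proposition \ref{prop-B}}
By Lemma \ref{lem-extract}, it remains to prove the following algebraic statement. Its use of the minimal model program is in the spirit of \cite{LX14}.

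\begin{lem}
For every $\Phi\in\cH^{\NA}(L_0)$ there is $\Phi'\in\cH^{\NA}(L)$ with $\Phi'\le\Phi+\eps A_X$ and
\[
\int\pp\,d\DHm_\Phi-E^{\NA}(\Phi')\le\frac{\eps^2}2\bigl(\sC^2+o(1)\bigr),
\]
where $o(1)\to0$ as $\eps\to0$, uniformly in $\Phi$.
\end{lem}

\begin{proof}
Here the constants $C$ are independent of $\eps$ and $\Phi$.

\setcounter{step}{0}
\begin{step}[The log canonical model]
Represent $\Phi$ by a semiample $\Q$-divisor $\mathcal L$ on a smooth equivariant modification $\cY\to Z\times\mathbb A^1$, which is an isomorphism away from $0$. Let $\mathcal D$ be the strict transform of $\sum(-k_i)_+E_i\times\mathbb A^1$. We may assume that $\mathcal D+\cY_0$ has simple normal crossing support. Consider
\[
\mathcal M=K_{\cY/\mathbb A^1}+\mathcal D+\cY_{0,\mathrm{red}}-\cY_0+\beta\mathcal L .
\]
Since $\cY_0\sim0$ and $\mathcal L$ is semiample and big, $\mathcal M$ is $\Q$-linearly equivalent to the log canonical divisor of a klt pair with big boundary. On a general fibre it is $\beta\pi^*L$ plus an effective exceptional divisor. By \cite{BCHM10} it has an ample model over $\mathbb A^1$. This is a normal ample test configuration for $(X,\beta L)$. Dividing its polarization by $\beta$, we obtain $\Phi'\in\cH^{\NA}(L)$.

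At the valuation given by a component of $\cY_0$, the function defined by $\eps\mathcal M$ equals $\Phi+\eps A_X$ \cite[Section 4]{BHJ17}. Hence $\Phi'\le\Phi+\eps A_X$ there, with equality if the component is not contracted. The pair $(\cY,\mathcal D+\cY_{0,\mathrm{red}})$ is log canonical, so the ample model does not depend on $\cY$. Thus $\Phi'\le\Phi+\eps A_X$ everywhere, with equality on the support of $\sm=\MA(\Phi')$.

Put $e=E^{\NA}(\Phi)-E^{\NA}(\Phi')$. By the definition of the energy of $\sm$ and \eqref{eq-BJ},
\begin{equation}\label{eq-e}
e\le\|\sm\|_{L_0}-\|\sm\|_L-\eps\int A_X\,d\sm\le\eps\bigl(\sC+o(1)\bigr)\|\Phi'\|_2 .
\end{equation}
The quantity to be estimated is $e-\int\kappa\,d\DHm_\Phi$. So we may assume that $e\ge0$.
\end{step}

\begin{step}[Comparison of the Duistermaat--Heckman measures]
Let $G$ and $G'$ be the distribution functions of $\DHm_\Phi$ and $\DHm_{\Phi'}$. Choose a rational $c=1+O(\eps)$, $c\ge1$, with $cL_0-L$ ample. For divisible $m$, take $\sigma_0\in H^0(X,m(cL_0-L))$ that does not vanish along the centres of the valuations in the support of $\sm$. At these valuations $\Phi'\ge\Phi$. Hence $\sigma\sigma_0\in F^{cm\lambda}H^0(X,cmL_0)$ implies $\sigma\in F^{m\lambda}H^0(X,mL)$. Comparing codimensions, we get
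\begin{equation}\label{eq-G}
G\ge(1-C\eps)G' .
\end{equation}

Put $E'=E^{\NA}(\Phi')$ and $d=\sup\Phi-E'=J(\Phi)+e$. Note that $\sup\Phi\ge\sup\Phi'$. Both $e$ and $\frac12\|\Phi\|_1$ are at most $\int_{E'}^{\sup\Phi}(1-G)$. By \eqref{eq-G}, this integral is at most $J(\Phi')+C\eps d$. It follows that $d\le C\|\Phi'\|_2$ for small $\eps$. Since $\int(G'-G)=e\ge0$,
\begin{equation}\label{eq-G2}
\int(G-G')_+\le\int(G'-G)_+\le C\eps\int_{-\infty}^{\sup\Phi}G'=C\eps d\le C\eps\|\Phi'\|_2 .
\end{equation}
\end{step}

\begin{step}[Conclusion]
Let $R^2=\int w^2\,d\DHm_{\Phi'}(w)$. Then $\|\Phi'\|_2\le R$ and $\sup\Phi'\le CR$. So $\int\kappa\,d\DHm_{\Phi'}\ge R^2/(2+CR)$. Write
\[
\int\kappa\,d\DHm_\Phi=\int_{-\infty}^0|\kappa'|\,G+\int_0^\infty\kappa'\,(1-G).
\]
We estimate the first integral by \eqref{eq-G}. In the second we keep only the interval $[0,(\sup\Phi')_+]$, where $\kappa'\le C\min\{R,1\}$, and use \eqref{eq-G2}. This gives
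\[
\int\kappa\,d\DHm_\Phi\ge(1-C\eps)\int\kappa\,d\DHm_{\Phi'}-C\eps R\min\{R,1\}\ge\frac{(1-C\eps)R^2}{2+CR}.
\]
By \eqref{eq-e},
\[
e-\int\kappa\,d\DHm_\Phi\le\eps\bigl(\sC+o(1)\bigr)R-\frac{(1-C\eps)R^2}{2+CR}.
\]
The right side is negative unless $R=O(\eps)$. In that range its maximum is at most $\frac{\eps^2}2(\sC^2+o(1))$.
\end{step}
\end{proof}

This proves Proposition \ref{prop-B}, and with it Theorems \ref{thm-slope} and \ref{thm-main}.

\begin{thebibliography}{BCHM10}
\small
\bibitem[BBJ21]{BBJ21} R. Berman, S. Boucksom, M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem[BC11]{BC11} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
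\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem[BHJ19]{BHJ19} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BJ23]{BJ23} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, arXiv:2206.09492.
\bibitem[BM16]{BM16} F. Bogomolov, M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016.
\bibitem[BP10]{BP10} B. Berndtsson, M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.
\bibitem[Bry01]{Bry01} R. Bryant, \emph{Bochner--K\"ahler metrics}, J. Amer. Math. Soc. 14 (2001).
\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj, A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).
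\bibitem[CO75]{CO75} B.-Y. Chen, K. Ogiue, \emph{Some characterizations of complex space forms in terms of Chern classes}, Quart. J. Math. 26 (1975).
\bibitem[DDL18]{DDL18} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
\bibitem[DGP24]{DGP24} S. Druel, H. Guenancia, M. P\u aun, \emph{A decomposition theorem for $\Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. 362 (2024).
\bibitem[DLM06]{DLM06} X. Dai, K. Liu, X. Ma, \emph{On the asymptotic expansion of Bergman kernel}, J. Differential Geom. 72 (2006).
\bibitem[DNT21]{DNT21} E. Di Nezza, S. Trapani, \emph{Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).
\bibitem[Don05]{Don05} S. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).
\bibitem[DP10]{DP10} J.-P. Demailly, N. Pali, \emph{Degenerate complex Monge--Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).
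\bibitem[DS20]{DS20} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem[DX24]{DX24} T. Darvas, M. Xia, \emph{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. 28 (2024).
\bibitem[DZ25]{DZ25} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.
\bibitem[EGZ09]{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[GKKP11]{GKKP11} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[GKP22]{GKP22} D. Greb, S. Kebekus, T. Peternell, \emph{Projective flatness over klt spaces and uniformisation of varieties with nef anti-canonical divisor}, J. Algebraic Geom. 31 (2022).
\bibitem[GKPT19]{GKPT19} D. Greb, S. Kebekus, T. Peternell, B. Taji, \emph{The Miyaoka--Yau inequality and uniformisation of canonical models}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
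\bibitem[GKPT20]{GKPT20} D. Greb, S. Kebekus, T. Peternell, B. Taji, \emph{Harmonic metrics on Higgs sheaves and uniformization of varieties of general type}, Math. Ann. 378 (2020).
\bibitem[GP26]{GP26} H. Guenancia, M. P\u aun, \emph{A complex analytic approach to orbifold Chern classes on singular varieties and its applications}, arXiv:2601.08627.
\bibitem[Gue16]{Gue16} H. Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. 3 (2016).
\bibitem[GZ15]{GZ15} Q. Guan, X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).
\bibitem[HI26a]{HI26a} T. Hisamoto, M. Iwai, \emph{The Miyaoka--Yau inequality and the delta invariant for Fano varieties I: klt Fano case}, arXiv:2607.25181.
\bibitem[HI26b]{HI26b} T. Hisamoto, M. Iwai, \emph{The Miyaoka--Yau inequality and the delta invariant for Fano varieties II: soliton case}, arXiv:2610.38137.
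\bibitem[His26]{His26} T. Hisamoto, \emph{Lower bound of the Calabi functional and non-Archimedean K-energy}, arXiv:2611.11938.
\bibitem[IJZ25]{IJZ25} M. Iwai, S. Jinnouchi, S. Zhang, \emph{The Miyaoka--Yau inequality for singular varieties with big canonical or anticanonical divisors}, arXiv:2507.08522.
\bibitem[IMM24]{IMM24} M. Iwai, S. Matsumura, N. M\"uller, \emph{Minimal projective varieties satisfying Miyaoka's equality}, arXiv:2404.07568.
\bibitem[Kam94]{Kam94} Y. Kamishima, \emph{Uniformization of K\"ahler manifolds with vanishing Bochner tensor}, Acta Math. 172 (1994).
\bibitem[KB26]{KB26} \emph{A Kamishima--Bryant uniformization theorem for klt varieties with Bochner-flat K\"ahler metrics}, arXiv:2612.45758.
\bibitem[KST07]{KST07} S. Kebekus, L. Sol\'a Conde, M. Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007).
\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
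\bibitem[LT18]{LT18} S. Lu, B. Taji, \emph{A characterization of finite quotients of abelian varieties}, Int. Math. Res. Not. (2018).
\bibitem[LW26]{LW26} H. Li, B. Wang, \emph{Calabi-energy sublevels, K-stability and Calabi flow}, arXiv:2611.14189.
\bibitem[LX14]{LX14} C. Li, C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).
\bibitem[Miy77]{Miy77} Y. Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent. Math. 42 (1977).
\bibitem[RWN14]{RWN14} J. Ross, D. Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem[Sim88]{Sim88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Tak00]{Tak00} S. Takayama, \emph{Simple connectedness of weak Fano varieties}, J. Algebraic Geom. 9 (2000).
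\bibitem[Tian92]{Tian92} G. Tian, \emph{On stability of the tangent bundles of Fano varieties}, Internat. J. Math. 3 (1992).
\bibitem[Web77]{Web77} S. Webster, \emph{On the pseudo-conformal geometry of a K\"ahler manifold}, Math. Z. 157 (1977).
\bibitem[Yau77]{Yau77} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977).
\end{thebibliography}

\end{document}
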